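\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Disk}{\mathcal D\mathrm{isk}}\newcommand{\fr}{\mathrm{fr}}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Conf}{Conf}\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator*{\colim}{colim}

\title{Embedding calculus diverges for every\\ closed orientable $3$-manifold}
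\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every closed orientable $3$-manifold $M$, the map from $\Diff(M)$ to the limit $T_\infty\Emb(M,M)$ of its Taylor tower is not a weak equivalence. If $M$ has an aspherical prime summand, then $\pi_2T_\infty\Emb(M,M)$ is uncountable. Otherwise the map misses torsion classes in infinitely many degrees.

The missing classes come from homology spheres. We attach to each framed integral homology $3$-sphere an element of $\pi_3\Aut(E_3)$, where $E_3$ is the little $3$-disks operad, and show that it determines the Kontsevich--Kuperberg--Thurston invariant.
\end{abstract}

\tableofcontents

\section{Introduction}

A smooth $d$-manifold $M$ defines a presheaf $\cY_M=\Emb(-,M)$ on the $\infty$-category $\Disk$ of finite disjoint unions of copies of $\R^d$. \emph{Embedding calculus} approximates embeddings by maps of such presheaves \cite{BW13}:
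\[
\Emb(M,W)\longrightarrow T_\infty\Emb(M,W):=\Map_{\PSh(\Disk)}(\cY_M,\Emb(-,W)).
\]
Goodwillie, Klein and Weiss proved that this is an equivalence in codimension at least three \cite{GK,GW}. For closed $M$, Haya Enriquez \cite{HE} turns a triangulation into a cofinal functor $\Delta^{op}\to\Disk_{/M}$. This presents the target as the totalization of a cosimplicial space, in any codimension. It is then natural to ask what is being computed when $W=M$, that is, whether
\begin{equation}\label{comparison}
\Diff(M)\longrightarrow T_\infty\Emb(M,M)
\end{equation}
is an equivalence.

Krannich and Kupers showed that it is one for $d\le2$ \cite{KKs}, and that it is never one for spin manifolds of dimension $d\ge5$ \cite[Corollary D]{KK}. Their proof of the second statement reduces to a disk by an invariance theorem which needs $d\geq5$. In dimension three they give several examples of failure, including $D^3$ and $S^3$. To our knowledge the general case was open, in particular for hyperbolic manifolds. We settle it for all closed orientable $3$-manifolds. Homotopy groups are based at the identity.

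\begin{theorem}\label{main}
Let $M$ be a closed connected orientable $3$-manifold. Then \eqref{comparison} is not a weak equivalence. More precisely:
\begin{enumerate}
\item If $M$ has an aspherical prime summand, then $\pi_2T_\infty\Emb(M,M)$ is uncountable.
\item Otherwise, for every $r\ge1$ and all but finitely many primes $p$, the cokernel of \eqref{comparison} on $\pi_{2p-4}$ contains $(\Z/p)^r$.
\end{enumerate}
\end{theorem}

The classes come from automorphisms of the operad $E_3$. Those of its rationalization are described by graph homology \cite{FTW,FW}. This does not by itself produce automorphisms of $E_3$, because rationalization does not commute with the limit over all arities. We construct them geometrically. Let $\cA_n$ be the real vector space of connected trivalent graphs with $2n$ vertices, modulo the AS and IHX relations. Let $z_n(H,\tau)\in\cA_n$ be the Kontsevich--Kuperberg--Thurston invariant of a framed homology sphere.

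\begin{theorem}\label{spheres}
Every framed integral homology $3$-sphere $(H,\tau)$ determines a class $\Phi(H,\tau)\in\pi_3\Aut(E_3)$, and there are homomorphisms $\zeta_n:\pi_3\Aut(E_3)\to\cA_n$ with
\[
\zeta_n(\Phi(H,\tau))=z_n(H,\tau)\qquad\text{for all }n\ge1.
\]
The group $\pi_3\Aut(E_3)$ has infinite rank and is uncountable.
\end{theorem}

\subsection{Overview of the proof}

Boavida de Brito and Weiss proved an Alexander trick for the configuration category of a disk \cite[Theorem 1.4]{BW18}. In Section \ref{sec:alex} we prove one for homology balls. It maps the configuration spaces of a punctured homology sphere to those of $\R^3$, and $\Phi$ is the derivative of this map. In Section \ref{sec:kkt} we recover $z_n$ from the derivative. In Section \ref{sec:restrict} we restrict along $E_1\to E_3$ and obtain uncountably many classes in degree $3$, together with $p$-torsion in degree $2p$.

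A map $M\to\Aut(E_3)$ can be used to twist $\cY_M$, so a loop of such maps gives an automorphism of $\cY_M$ (Section \ref{sec:twist}). We detect these automorphisms on knots, after passing to a covering space. If $M$ has an aspherical summand, we use one essential knot and a one-dimensional version of the torus trick of \cite{BWt} (Section \ref{sec:torus}). Otherwise a finite cover of $M$ is swept out by circles which lift to unknots in $S^3$ (Section \ref{sec:sweep}).

\subsection{Conventions and notations}
\begin{itemize}
\item Operads are indexed by finite sets, and are a point in arities $0$ and $1$. For $S\subset I$ we put $I/S=(I\setminus S)\sqcup\{*\}$ and write $\circ_S:Q(I/S)\times Q(S)\to Q(I)$ for the composition. Inserting the nullary operation gives restrictions $x\mapsto x|_J$ for $J\subset I$.
\item For $m=1,3$, we write $\cE_m$ for the derived mapping space $\Map(E_m,E_3)$, based at the standard map. The base component of $\cE_3$ is that of $\Aut(E_3)$. We write $\cE_m^\Q$ when the target is rationalized, and $\cE_m^{\le k}$ for maps defined in arities at most $k$.
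\item In Sections \ref{sec:operads} to \ref{sec:kkt}, a manifold with corners is identified with its simplicial set of smooth singular simplices, and a union of faces with the union of their simplicial sets. This preserves weak homotopy types. A form on a simplicial set is a compatible family of smooth forms on its simplices.
\item $N$ denotes $S^1\times\R^2$ with its product framing, where $S^1=\R/\Z$.
\end{itemize}

\section{About the Fulton--MacPherson operad}\label{sec:operads}

We model $E_3$ by the Fulton--MacPherson operad $F$, see \cite{LV,Sal}. For $|I|\ge2$, the space $F(I)\simeq\Conf(I,\R^3)$ is a compact manifold with corners of dimension $3|I|-4$, with a free action of $\Sigma_I$. It is simply connected, and its homology vanishes above degree $2|I|-2$. Its faces are the images of the compositions, and $F(2)=S^2$.

Put $M_IQ=\lim_{J\subsetneq I}Q(J)$. An operad $Q$ is \emph{Reedy fibrant} if all maps $Q(I)\to M_IQ$ are fibrations. In the corresponding model structure \cite[II.8.4]{Fre}, $F$ is cofibrant, since it is obtained by freely attaching the pairs $(F(I),\partial F(I))$. Hence strict maps from $F$ to a Reedy fibrant operad compute the derived mapping space \cite{FTWs}. The same holds for the one-dimensional operad $F_1$.

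\begin{lemma}\label{fg}
For $i\ge3$, the group $\pi_i\cE_m^{\le k}$ is finitely generated. With the rationalized target, it is a finite-dimensional rational vector space.
\end{lemma}
\begin{proof}
As in \cite{Gop}, the fibre of $\cE_m^{\le k}\to\cE_m^{\le k-1}$ is a space of sections over a finite relative complex, namely the space of operations of arity $k$ modulo $\Sigma_k$, relative to its boundary. The sections take values in the total fibre of the cube $J\mapsto\Conf(J,\R^3)$, whose homotopy groups in degrees at least $2$ are finitely generated. We conclude by induction on $k$ and on the cells. The rational case is identical.
\end{proof}

Let $\cZ\simeq K(\R,2)$ be the simplicial vector space of closed smooth $2$-forms on the standard simplices. Let $G(I)$ consist of the families $(w_{ij})_{i\neq j}$ in $\cZ$ with $w_{ji}=-w_{ij}$. This is an operad, with
\begin{equation}\label{rule}
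(w\circ_Sw')_{ij}=w'_{ij}\ \text{ if }i,j\in S,\qquad (w\circ_Sw')_{ij}=w_{\bar\imath\bar\jmath}\ \text{ otherwise},
\end{equation}
where $\bar\imath$ is the image of $i$ in $I/S$. An operad map $Q\to G$ amounts to an antisymmetric closed $2$-form on $Q(2)$. In particular the rotation-invariant form $\omega$ of volume one on $S^2$ defines a map $F\to G$.

\begin{definition}
A \emph{target} is a factorization $F\xrightarrow{\iota}Q\to G$ in which $\iota$ is a real homology isomorphism and $Q\to G$ is a Reedy fibration. The latter means that $Q(2)\to\cZ$ and the maps $Q(I)\to M_IQ$ for $|I|\ge3$ are Kan fibrations. We write $\omega_Q$ for the form on $Q(2)$, and $A(Q)$ for the Kan complex of operad maps $F\to Q$ over $G$.
\end{definition}

The homotopy groups of $\Map(F,G)$ are the antisymmetric parts of $H^{2-i}(S^2;\R)$, so they vanish for $i>0$. Thus $A(Q)$ is equivalent to a union of components of $\Map(F,Q)$.

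Fix a target $Q_\Z$ for which $\iota$ is a weak equivalence. Its form extends along the inclusion of $Q_\Z(2)$ in its Bousfield--Kan rationalization, and can then be antisymmetrized. Factoring again gives a map of targets $Q_\Z\to Q_\Q$ which is a rationalization in each arity. On base components, $A(Q_\Z)\to A(Q_\Q)$ models $\cE_3\to\cE_3^\Q$.

\section{An Alexander trick for homology spheres}\label{sec:alex}

Let $H$ be an oriented integral homology $3$-sphere. Choose $\infty\in H$, and identify the end of $\check H=H\setminus\{\infty\}$ with that of $\R^3$. A \emph{framing} $\tau$ is a parallelization of $\check H$ which is standard near $\infty$.

Let $C_H(I)$ be the compactification of $\Conf(I,\check H)$ used in \cite{KT,Les}, obtained by blowing up the diagonals and the loci at infinity. It is an orientable manifold with corners of dimension $3|I|$ with a free $\Sigma_I$-action. Using $\tau$, its faces are the images of embeddings
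\begin{align*}
\circ_S&:C_H(I/S)\times F(S)\to C_H(I), && |S|\ge2 &&\text{(the points of $S$ collide)},\\
\circ_S&:F(I/S)\times C_H(S)\to C_H(I), && S\subsetneq I &&\text{(the other points go to infinity)}.
\end{align*}
Together with the restrictions, these satisfy the same associativity relations as the compositions of an operad, and faces meet exactly as these relations prescribe. For $x\in C_H(I)$, let $x_i\in C_H(1)$ be the position of the point $i$. The manifold $C_H(1)$ is a homology ball with boundary $F(2)$.

A \emph{propagator} is an antisymmetric closed $2$-form $\omega_H$ on $C_H(2)$ whose restriction to each face is obtained from $\omega$ by the rule \eqref{rule}. Propagators exist \cite{Les}, and we fix one.

\begin{lemma}\label{acyclic}
Let $|I|\geq2$. The inclusion of the face $C_H(1)\times F(I)$ in $C_H(I)$ is an integral homology isomorphism. So is the inclusion of the union $L(I)$ of all the other faces.
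\end{lemma}
\begin{proof}
As $C_H(1)$ is acyclic, the first claim says that a chart induces a homology isomorphism $\Conf(I,\R^3)\to\Conf(I,\check H)$. Compare the fibrations which forget one point. The map on fibres is a homology isomorphism. The monodromy is trivial, since the reduced homology of the fibre is generated by small spheres around the other points. The claim follows by induction. Lefschetz duality then gives
\[
H_j(C_H(I),L(I))\cong H^{3|I|-j}(C_H(I),C_H(1)\times F(I))=0.\qedhere
\]
\end{proof}

\begin{proposition}\label{alexander}
Let $Q=Q_\Z$. Consider pairs consisting of a map $a:C_H(1)\to\Map(F,Q)$, equal to $\iota$ on the boundary, and equivariant maps $\phi:C_H(I)\to Q(I)$ which commute with restrictions and satisfy
\begin{equation}\label{twisted}
\phi(x\circ_S\theta)=\phi(x)\circ_Sa(x_*)(\theta),\qquad \phi(\theta\circ_Sx)=\iota(\theta)\circ_S\phi(x).
\end{equation}
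The space of such pairs is contractible. It contains a pair with $\phi^*\omega_Q=\omega_H$, and for this pair $a$ takes values in $A(Q)$.
\end{proposition}
\begin{proof}
Suppose that $a$ and $\phi$ are given in arities less than $|I|$, where $|I|\ge2$. Then \eqref{twisted} prescribes $\phi$ on each face in $L(I)$. These prescriptions agree on intersections and are compatible with restrictions. This follows from associativity, from \eqref{twisted} in lower arities, and from the boundary condition on $a$. So we must choose an equivariant diagonal in the square
\[
\begin{array}{ccc}
L(I)&\longrightarrow&Q(I)\\
\downarrow&&\downarrow\\
C_H(I)&\longrightarrow&M_IQ.
\end{array}
\]
There is no further choice or condition. Indeed, the case $S=I$ of \eqref{twisted} forces $a(x)(\theta)=\phi(x\circ_I\theta)$. The values prescribed on $C_H(1)\times\partial F(I)$ then say that $a(x)$ respects compositions, and those on $\partial C_H(1)\times F(I)$ say that $a=\iota$ on the boundary.

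The space $Q(I)$ is simply connected and $M_IQ$ is a homotopy limit of simply connected spaces. Both are therefore local with respect to integral homology. By Lemma \ref{acyclic}, the space of diagonals is contractible. The same holds equivariantly because the action on $C_H(I)$ is free, and it holds with parameters. Thus the space of pairs is the limit of a tower of trivial fibrations.

For the last claim, replace $M_2Q=*$ by the simply connected space $\cZ$, and use $\omega_H$ as the lower map in arity $2$. On the face $C_H(1)\times F(2)$ the form $\omega_H$ equals $\omega$, so $a$ lies over $G$.
\end{proof}

\begin{definition}
For a target $Q$, a \emph{filling} is a contractible simplicial set $B\supset F(2)$ with a map $a:B\to A(Q)$ equal to $\iota$ on $F(2)$. Since $B/F(2)\simeq S^3$, it has a class $[B,a]\in\pi_3A(Q)$.
\end{definition}

The base component of $\cE_3$ is a simple space and $C_H(1)$ is acyclic. Hence the map $a$ of Proposition \ref{alexander} extends over the cone on $C_H(1)$, uniquely up to homotopy. We define $\Phi(H,\tau)\in\pi_3\cE_3$ as the class of this filling. By the proposition, it does not depend on $\omega_H$ or on the pair.

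\section{The homomorphisms $\zeta_n$}\label{sec:kkt}

Let $\Gamma$ range over the connected trivalent graphs without loops on the vertex set $\{1,\dots,2n\}$, with numbered and oriented edges. Given forms $\omega_{ij}$, let $\omega_\Gamma$ be their product over the edges of $\Gamma$, and put
\[
\Omega_n=\frac1{(2n)!\,(3n)!\,2^{3n}}\sum_\Gamma\omega_\Gamma\otimes[\Gamma],\qquad [\Gamma]\in\cA_n .
\]
By definition $z_n(H,\tau)=\int_{C_H(2n)}\Omega_n$, where the $\omega_{ij}$ are the pullbacks of $\omega_H$. We need the following consequence of the universality of $\exp(\sum z_n)$ among real finite type invariants.

\begin{theorem}[Kuperberg--Thurston \cite{KT}, see also \cite{Les}]\label{universal}
For every $n$, the vectors $(z_1,\dots,z_n)(H,\tau)$ span $\cA_1\oplus\dots\oplus\cA_n$.
\end{theorem}

Each $\cA_n$ is nonzero, as the $\mathfrak{sl}_2$ weight system shows.

\subsection{The invariant of a bimodule}

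\begin{definition}
An \emph{admissible bimodule} is a symmetric sequence $X$ of simplicial sets with $X(\emptyset)=*$, together with the following structure and property.
\begin{enumerate}
\item Insertions $X(I/S)\times F(S)\to X(I)$ for $S\ne\emptyset$, and $F(I/S)\times X(S)\to X(I)$ for all $S$, satisfying the operad axioms.
\item Closed $2$-forms $\omega_{ij}=-\omega_{ji}$ on $X(I)$, compatible with bijections, whose pullbacks along insertions obey \eqref{rule}.
\item For $I\neq\emptyset$ and $j\ge3|I|-1$, we have $H_j(X(I);\R)=0$.
\end{enumerate}
\end{definition}

By Lemma \ref{acyclic}, $C_H$ is admissible. We now replace its fundamental classes by something which exists for every $X$.

Let $\tilde CX(r)$ be the real chains of $X(r)$, twisted by the sign representation, with degrees lowered by $3r-3$. This is the threefold operadic suspension. The shuffle product makes $\tilde CF$ a differential graded operad which acts on $\tilde CX$. Summing the insertions over all subsets $S$ gives the usual pre-Lie product $\bullet$ on sequences of invariant chains.

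There is an element $\mu=(\mu_r)_{r\ge2}\in\prod\tilde CF(r)^{\Sigma_r}$ of degree $-1$ with $\partial\mu+\mu\bullet\mu=0$, where $\mu_2$ is a fundamental cycle of $S^2$. Indeed, the obstruction to finding $\mu_r$ lies in $H_{3r-5}(F(r))$, which is zero for $r\geq4$. For $r=3$ this group is the irreducible two-dimensional representation of $\Sigma_3$, so the obstruction vanishes by symmetry. Looking at one face, we see by induction that $\mu_r$ is a relative fundamental cycle of $F(r)$.

On $\prod_{r\ge0}\tilde CX(r)^{\Sigma_r}$ we then have the differential
\[
Dc=\partial c+\mu\bullet c-(-1)^{|c|}c\bullet\mu .
\]

\begin{lemma}\label{cycle}
Let $X$ be admissible. There is a $D$-cycle $c$ of degree $3$ whose component $c_0$ is the point. The element $z_n(X):=\int_{c_{2n}}\Omega_n$ does not depend on $c$. It is therefore preserved by maps of admissible bimodules which respect the forms.
\end{lemma}
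\begin{proof}
The chain $c_r$ has dimension $3r$. The obstructions to the existence of $c$ lie in the groups $H_{3r-1}(X(r))$, and those to its uniqueness up to a $D$-boundary lie in the groups $H_{3r}(X(r))$, for $r\geq1$. All vanish. It remains to show that $\Omega_n$ has integral zero on $(De)_{2n}$ for every $e$. Put $I=\{1,\dots,2n\}$.

The term $\partial e$ contributes zero because the forms are closed. Along an insertion at $S$, the form $\omega_\Gamma$ pulls back to the external product of $\omega_{\Gamma/S}$ and $\omega_{\Gamma|S}$, so Fubini's theorem applies.

Consider a term $\mu_{I/S}\circ_Se_S$ and put $j=|I\setminus S|\geq1$. The graph $\Gamma/S$ has at least $3j/2$ edges, while $F(I/S)$ has dimension $3j-1$. So $\omega_{\Gamma/S}=0$.

Consider a term $e_{I/S}\circ_S\mu_S$. If $|S|\ge3$, then $\int_{F(S)}\omega_{\Gamma|S}=0$ by Kontsevich's vanishing lemma \cite{Kon,LV}. If $|S|=2$, only graphs with exactly one edge in $S$ contribute. Group these by the quotient $\Gamma/S$, which has one vertex of valence four. The classes $[\Gamma]$ in each group sum to zero by the IHX relation.
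\end{proof}

\begin{lemma}\label{agree}
We have $z_n(C_H)=\epsilon_nz_n(H,\tau)$, with a sign $\epsilon_n$ independent of $(H,\tau)$.
\end{lemma}
\begin{proof}
The boundary of $c_r$ lies in $\partial C_H(r)$. Its part on the face where all points go to infinity is $\pm\mu_{r+1}$, with a universal sign. As $C_H(r)$ is connected, $c_r$ is a relative fundamental cycle up to a universal sign.
\end{proof}

\subsection{The bimodule of a filling}

Let $Q$ be any target and $(B,a)$ a filling. Put $X_B(I)=Q(I)\times B^I$, with the forms pulled back from $Q$, and define
\[
(q,b)\circ_S\theta=(q\circ_Sa(b_*)(\theta),b'),\qquad \theta\circ_S(q,b)=(\iota(\theta)\circ_Sq,b'').
\]
In $b'$, all points of $S$ receive the label $b_*$. In $b''$, each new point $j$ receives the label $\theta|_{\{*,j\}}\in F(2)\subset B$. The operad axioms hold because $a$ is a family of operad maps equal to $\iota$ on $F(2)$. The rule \eqref{rule} holds because $a$ lies over $G$. So $X_B$ is admissible.

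\begin{proposition}\label{additive}
The assignment $[B,a]\mapsto z_n(X_B)$ is a well-defined homomorphism $\pi_3A(Q)\to\cA_n$, natural in the target $Q$.
\end{proposition}
\begin{proof}
If two fillings have the same class, the map $B_1\cup_{F(2)}B_2\to A(Q)$ extends over a cone. Both then map to a third filling, and Lemma \ref{cycle} shows that they have the same invariant. The same lemma gives naturality.

For additivity, let $P(I)$ be a fibre of $F(I\sqcup\{p_1,p_2\})\to F(\{p_1,p_2\})$. It compactifies the configuration space of $\R^3$ minus two points, so its homology vanishes above degree $2|I|$. The space $P(1)$ has one outer and two inner boundary spheres. Glue two fillings $B_1,B_2$ to the inner spheres and put $a=\iota$ on $P(1)$. This gives a filling $B$ whose class is the sum of the two classes. Define
\[
\gamma:P(I_0)\times X_{B_1}(I_1)\times X_{B_2}(I_2)\to X_B(I_0\sqcup I_1\sqcup I_2)
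\]
by inserting in $Q$ at $p_1$ and $p_2$. Points of $I_0$ are labelled by their position in $P(1)$, and the other points keep their labels. This map commutes with the insertions of $F$. Moreover, inserting $\theta$ at $p_l$ in the first factor has the same effect as letting $\theta$ act on the left of $X_{B_l}$.

Give $\prod\tilde CP(r)^{\Sigma_r}$ the grading and differential of the twisted operad in arity two \cite{DW}. This is the formula for $D$, where $\mu$ may now also be inserted at $p_1$ or at $p_2$. By the preceding sentence about $\theta$, these extra terms cancel the terms $\mu\bullet c$ of the other two factors. So $\gamma$ induces a chain map on the tensor product of the three complexes.

There is a cycle $\nu$ of the first complex with $\nu_0$ a point and $\nu_r$ of dimension $3r$. The obstruction to $\nu_1$ is the outer sphere minus the two inner ones, which is zero in $H_2(P(1))$. For $r\ge2$ the obstruction lies in $H_{3r-1}(P(r))=0$. If $c^1,c^2$ are cycles as in Lemma \ref{cycle}, then so is $\gamma(\nu,c^1,c^2)$, once the sign of $\nu$ is chosen correctly.

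The integral of $\omega_\Gamma$ on this cycle is a sum over decompositions $I_0\sqcup I_1\sqcup I_2$ of the vertices. A term vanishes unless $\Gamma|I_l$ has $3|I_l|/2$ edges for $l=1,2$. As $\Gamma$ is connected and trivalent, one of the three sets must then contain all the vertices. For $I_0$, the form is pulled back from $F(2n)$, of dimension $6n-4$, and is zero. The other two cases give $z_n(X_{B_1})$ and $z_n(X_{B_2})$.
\end{proof}

Let $\zeta_n$ be $\epsilon_n$ times this homomorphism.

\begin{corollary}\label{rank}
We have $\zeta_n(\Phi(H,\tau))=z_n(H,\tau)$. The image of $\pi_3\cE_3\to\pi_3\cE_3^\Q$ has infinite rank.
\end{corollary}
\begin{proof}
Let $B$ be the filling which defines $\Phi(H,\tau)$. By \eqref{twisted}, $x\mapsto(\phi(x),(x_i)_i)$ is a map of bimodules $C_H\to X_B$, and it respects the forms. Lemmas \ref{cycle} and \ref{agree} give the formula. Each $\zeta_n$ factors through $\pi_3\cE_3^\Q$ by naturality, so the second claim follows from Theorem \ref{universal}.
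\end{proof}

\section{Restriction to $E_1$}\label{sec:restrict}

We use the following known fact about the rationalized operads.

\begin{theorem}[Fresse, Turchin, Willwacher]\label{hair}
The restriction $\pi_3\cE_3^\Q\to\pi_3\cE_1^\Q$ is injective.
\end{theorem}

It is assembled from the literature as follows. By \cite{FTW,FW}, the source is the homology of Kontsevich's graph complex $\mathrm{GC}_3$ in the degree of trivalent graphs, acting by derivations on the graph model of $E_3$. The inclusion $E_1\to E_3$ is formal \cite{LV}, and the target is the homology of the hairy graph complex $\mathrm{HGC}_{1,3}$ in the corresponding degree \cite{FTW}. The restriction attaches one hair to a vertex in all possible ways, and this is injective in homology \cite{TW1,TW2}. Concretely, deleting the hair and multiplying by the remaining valence of its vertex minus two is a chain map on graphs with one hair. On graphs of loop order $g\ge2$, the composite is multiplication by $2g-2$.

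\begin{corollary}\label{uncountable}
The image of $\pi_3\cE_3\to\lim_k\pi_3\cE_1^{\le k}$ is uncountable.
\end{corollary}
\begin{proof}
By Lemma \ref{fg} the rational tower has no $\lim^1$ term, so classes in $\pi_3\cE_1^\Q$ are detected at finite stages. By Corollary \ref{rank} and Theorem \ref{hair}, the image in the statement has infinite rank. Each $\pi_3\cE_3^{\le k}$ is finitely generated. So there are $k_1<k_2<\cdots$ and $x_l\in\pi_3\cE_3$ such that $x_l$ is zero in $\pi_3\cE_3^{\le k_l}$ and nonzero in $\pi_3\cE_1^{\le k_{l+1}}$. The sums $\sum e_lx_l$ with $e_l\in\{0,1\}$ converge in $\lim_k\pi_3\cE_3^{\le k}$, and have distinct restrictions. They lift to $\pi_3\cE_3$ by the Milnor sequence.
\end{proof}

For an odd prime $p$, the $p$-torsion of $\pi_{2p}(S^3)$ has order $p$, and its generator $\alpha_1$ is stably nontrivial.

\begin{proposition}\label{torsion}
For every $r$ and all but finitely many primes $p$, the group $\pi_{2p}\cE_3$ has a subgroup $(\Z/p)^r$ which injects into $\pi_{2p}\cE_1$.
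\end{proposition}
\begin{proof}
For a space $K$, let $R(K)=\Q\otimes\mathbb S^K$ be the rationalization of its spherical cochains. Let $\rho(K)$ be the space of maps of rational $E_\infty$-algebras $R(K)\to\Q$. The functor $\rho$ preserves products of finite complexes. For a simply connected finite complex, the natural map $K\to\rho(K)$ is the rationalization, by Sullivan's theory. A map $y:K\to\cE_1$ is an operad map $E_1\to\Map(K,E_3)$. Applying $\rho$ gives $E_1\to\Map(\rho(K),\rho(E_3))$. So the composite $K\to\cE_1\to\cE_1^\Q$ extends to $\hat y:\rho(K)\to\cE_1^\Q$, naturally in $K$.

Choose $x_1,\dots,x_r\in\pi_3\cE_3$ with independent images in $\pi_3\cE_1^\Q$. Their product is a map $T=(S^3)^r\to\cE_3$. Let $y:T\to\cE_1$ be its restriction. We claim that the classes $x_i\circ\alpha_1$ span the required subgroup.

Otherwise, for infinitely many $p$ there is a nonzero $v_p\in(\Z/p)^r$ such that $v_p\alpha_1:S^{2p}\to T$ becomes null in $\cE_1$. These maps assemble to $g:V=\bigvee_pS^{2p}\to T$, with $yg$ null. Hence $\hat y\circ\rho(g)$ is null.

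The algebra $R(T)$ is free on classes $u_1,\dots,u_r$ of cohomological degree $3$, and
\[
g^*u_i=(v_{p,i}\,\alpha_1)_p\ \in\ H^3R(V)=\Q\otimes\prod_p\pi^s_{2p-3}.
\]
For some $i$, infinitely many entries are nonzero, and so $g^*u_i\ne0$. Choose a linear form $\lambda$ on $H^3R(V)$ such that the numbers $\lambda(g^*u_i)$ are integers, not all zero. As $V$ is a suspension, $R(V)$ is a loop object in augmented rational algebras, and thus a trivial square-zero extension of $\Q$. So $\lambda$ comes from a map of augmented algebras $R(V)\to R(S^3)$, that is, from an element of $\pi_3\rho(V)$. Its image under $\hat y\circ\rho(g)$ is $\sum_i\lambda(g^*u_i)\,x_i$, which is nonzero in $\pi_3\cE_1^\Q$. This is a contradiction.
\end{proof}

\section{Twisted presheaves and coverings}\label{sec:twist}

For a framed $3$-manifold $M$, put $\cY^\fr_M=\Emb^\fr(-,M)\in\PSh(\Disk^\fr)$. Such presheaves are right $E_3$-modules. The object $\mathsf R=\cY^\fr_{\R^3}$ is an $E_3$-algebra for Day convolution, and its endomorphism operad is $E_3$.

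The framing identifies the $\infty$-operad of disks in $M$ with the constant family of copies of $E_3$ over $M$ \cite[\S5.4.5]{HA}. A map $a:M\to\cE_3$ therefore makes $\mathsf R$ into an algebra $\mathsf R_a$ over this $\infty$-operad. Its factorization homology is
\[
\cY^\fr_{M,a}:=\int_M\mathsf R_a=\colim_{U\in\Disk_{/M}}\cY^\fr_{a_*U}.
\]
Here $a_*:\Disk_{/M}\to\Disk^\fr$ preserves the set of components. It modifies an embedding, over each component of its target, by the value of $a$ there. Forgetting the framings of the disks gives $\cY_{M,a}\in\PSh(\Disk)$. When $a$ is constant at the identity we recover $\cY^\fr_M$ and $\cY_M$. Passing to loops gives
\[
\partial_M:\Omega\Map(M,\cE_3)\longrightarrow\Aut(\cY^\fr_M)\longrightarrow\Aut(\cY_M).
\]
The construction is natural for framed embeddings $e:M'\to M$, so that $\partial_M(u)\circ e\simeq e\circ\partial_{M'}(u\circ e)$.

\begin{lemma}\label{finitecover}
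Let $f:\hat M\to M$ be a finite covering, with the induced framing, and let $i\ge2$. There is a homomorphism $\pi_i\Aut(\cY_M)\to\pi_i\Aut(\cY_{\hat M})$ which is compatible with lifting diffeomorphisms and sends $\partial_M(u)$ to $\partial_{\hat M}(u\circ f)$.
\end{lemma}
\begin{proof}
For a finite subset $S\subset\hat M$, the poset of finite disjoint unions of disks $U\subset M$ with $S\subset f^{-1}U$ is cofiltered. By \cite[Theorem A.3.1]{HA}, applied to framed configuration spaces, we get $\colim_U\cY_{f^{-1}U}\simeq\cY_{\hat M}$. Equivalently, $f^{-1}:\Disk_{/M}\to\Disk_{/\hat M}$ is cofinal.

Let $K=B\Sigma_s$, where $s$ is the degree of $f$. Presheaves over $\Map(-,K)$ are presheaves on the $\infty$-category of objects of $\Disk$ equipped with an $s$-sheeted covering. Passing to the total space extends to a colimit-preserving functor $\Lambda$ from these to $\PSh(\Disk)$. The covering $f$ makes $\cY_{M,a}$ a presheaf over $\Map(-,K)$. Since $a_*$ acts one component at a time, the total space over $a_*U$ is $(af)_*f^{-1}U$. By cofinality, $\Lambda\cY_{M,a}\simeq\cY_{\hat M,af}$, naturally in $a$.

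Finally, $\Map(M,K)$ is a $1$-type. So the automorphisms of $\cY_M$ over $\Map(-,K)$ have the same homotopy groups as $\Aut(\cY_M)$ in degrees at least $2$.
\end{proof}

For infinite coverings we only lift maps out of a subset. If $M'\to M$ is any covering, a lift of an embedding is an embedding, so there is a map
\begin{equation}\label{orbit}
\cY_M\times_{\Map(-,M)}\Map(-,M')\longrightarrow\cY_{M'}.
\end{equation}
A map $\cY_U\to\cY_M$ has an underlying map $U\to M$, read off in arity one. Through \eqref{orbit}, a lift of the latter to $M'$ gives a map $\cY_U\to\cY_{M'}$. The same holds in families, and for framed or twisted presheaves.

\section{The solid torus}\label{sec:torus}

For a point $a\in\cE_3$, regarded as a constant map, $\cY^\fr_{N,a}=\int_{S^1}\mathsf R_a$ is induced from the $E_1$-module of the circle along $a|_{E_1}$.

\begin{proposition}\label{torus}
Let $(a_b)_{b\in S^3}$ be a family in $\cE_3$. Suppose there is a family of maps $\cY^\fr_{N,a_b}\to\cY^\fr_N$ whose underlying maps induce the identity of $\pi_1N$. Then the composite $S^3\to\cE_3\to\cE_1^{\le k}$ is null for every $k$.
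\end{proposition}
\begin{proof}
We work with topological spaces. Let $Q$ be a Reedy fibrant replacement of the Kontsevich operad \cite{Sin}. It models $E_3$, and the standard map $F_1\to Q$ factors through a strictly associative and unital product, written $q\cdot q'$. Let $F_{S^1}$ and $F_\R$ be the Fulton--MacPherson modules of the circle and the line, which are cofibrant right $F_1$-modules \cite{Tur}. Represent the restricted family by operad maps $a_b:F_1\to Q$.

\emph{Step 1: a module of bounded configurations.} Let $T_C(I)$ be the space of families $q_J\in Q(J)$, indexed by the finite subsets $J\subset I\times\Z$, which are compatible with restrictions and satisfy the following condition:
\[
q_{J'\sqcup J''}=q_{J'}\cdot q_{J''}\quad\text{if the $\Z$-coordinates in $J''$ exceed those in $J'$ by at least $C$.}
\]
The group $\Z^I$ acts by translations on $T(I)=\colim_CT_C(I)$. Put $W(I)=T(I)\times_{\Z^I}\R^I$, where in $(q,s)$ the point $(i,n)$ has \emph{height} $s_i+n$. This is a right $Q$-module: an operation is inserted simultaneously at all the points $(*,n)$.

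The module $W$ is Reedy fibrant. Indeed, a lifting problem with compact source lies in some $T_C$, and we solve it for the $q_J$ by induction on $|J|$. If $J$ has a gap of size $C$, we use the product formula, which is unambiguous by associativity. Otherwise we use the fibration $Q(J)\to M_JQ$.

The preimage in $\R$ of a point of $F_{S^1}(I)$ is linearly ordered. Taking iterated products in this order defines a module map $F_{S^1}\to W$, and hence a map $\cY^\fr_N\to W$. Composing with the given family, we obtain a family of maps $\phi_b:F_{S^1}\to W$ which are module maps along $a_b$. In arity one, the height gives maps $h_b:S^1\to S^1$ of degree one. Lift these continuously in $b$ to maps $\tilde h_b:\R\to\R$.

\emph{Step 2: unwrapping.} A point $x\in F_{S^1}(I)$ together with lifts $t_i\in\R$ of its positions determines a point $y\in F_\R(I)$. The map $(x,t)\mapsto y$ is a proper surjection. Represent $\phi_b(x)$ by the pair $(q,s)$ with $s_i=\tilde h_b(t_i)$, and put
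\[
\psi_b(y)=q_{I\times\{0\}}\in Q(I).
\]
This depends only on $y$. To see it, write $x$ as a configuration $\bar x$ of distinct points with infinitesimal clusters $\theta_S$ inserted. Then $q_{I\times\{0\}}$ is computed from $\phi_b(\bar x)$, the $t_i$, and the restrictions of $a_b(\theta_S)$ to the subsets of $S$ on which $t_i$ is constant. All of these are determined by $y$. So $\psi_b:F_\R\to Q$ is a continuous family of module maps along $a_b$.

Fix $k$. The spaces $S^3\times F_{S^1}(I)$ are compact and $\tilde h_b(t)-t$ is bounded. Hence there is $C>0$ such that, in arities at most $k$,
\begin{equation}\label{gap}
\psi_b(y)=\psi_b(y')\cdot\psi_b(y'')
\end{equation}
whenever a gap of length at least $C$ separates $y$ into a left part $y'$ and a right part $y''$.

\emph{Step 3: contractibility.} Let $\mathcal B_k$ be the space of pairs of an operad map $a:F_1\to Q$ and a module map $\psi:F_\R\to Q$ along $a$, defined in arities at most $k$ and satisfying \eqref{gap}. Our family factors through $\mathcal B_k$, so it suffices to show that each $\mathcal B_r\to\mathcal B_{r-1}$ is a trivial fibration.

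The increasing configurations in $F_\R(r)$ form the space $\R\times K_r\times[0,\infty)$. Here $K_r$ is the associahedron, and the other coordinates are the first point and the diameter. To extend $(a,\psi)$ is to give $\psi$ on the quotient which collapses $\R\times K_r\times\{0\}$ to $K_r$, lifting a given map to $M_rQ$. The values on $K_r$ then define $a$.

The module structure prescribes $\psi$ over $\partial K_r$, and \eqref{gap} prescribes it where the largest gap is at least $C$. These prescriptions agree with each other and with the restrictions, by associativity and induction. The ratio of the largest gap to the diameter is a positive continuous function on $K_r$. After rescaling, the prescribed locus is thus the image of
\[
\R\times\big(\partial K_r\times[0,\infty)\ \cup\ K_r\times[1,\infty)\big).
\]
This is a contractible subcomplex of the contractible quotient. As $Q(r)\to M_rQ$ is a fibration, the claim follows.
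\end{proof}

\begin{lemma}\label{cover}
Let $M$ be a closed framed $3$-manifold with an aspherical prime summand. There are a framed embedding $e:N\to M$, a covering $M'\to M$ to which $e$ lifts, and a framed embedding $M'\to N$, such that $N\to M'\to N$ induces the identity on $\pi_1$.
\end{lemma}
\begin{proof}
By geometrization, the universal cover of a closed orientable prime $3$-manifold is $S^3$, $S^2\times\R$ or $\R^3$. Embedding the lifted summands one after another, we see that the universal cover $\tilde M$ embeds in $S^3$.

Let $P$ be an aspherical summand and $\gamma\in\pi_1P$ a nontrivial element, necessarily of infinite order. The cover $P'$ with group $\langle\gamma\rangle$ is irreducible and tame \cite[\S9]{Can}, so it is an open solid torus. The cover $M'$ of $M$ with this group is obtained from $P'$ by removing a locally finite family of disjoint balls. Each ball is replaced by one side of a sphere in $\tilde M$, and this embeds in the ball by the Schoenflies theorem. So $M'$ embeds in $P'\cong N$, preserving orientations and inducing an isomorphism on $\pi_1$.

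The two framings of $M'$ differ by a map $M'\to SO(3)$. After passing to the double covers of $M'$ and $N$, this map is trivial on $\pi_1$. It is then null, as $M'$ has the homotopy type of a $2$-complex and $\pi_2SO(3)=0$. Finally, let $e$ be a tubular neighbourhood of a knot in $M$ which represents the generator of $\pi_1M'$. After adding one twist if necessary, it is a framed embedding.
\end{proof}

\section{Sweeping by unknots}\label{sec:sweep}

We use Hatcher's theorem \cite{Hat} in the following forms: $\Diff^+(S^3)\simeq SO(4)$, and the groups $\Diff_\partial(D^3)$ and $\Diff_\partial(S^1\times D^2)$ are contractible. Embed $N$ in $S^3$ as a neighbourhood of an unknot. Let $\cK$ be the homotopy orbit space of $\Diff^+(S^3)$ acting on the component of this embedding in $\Map(\cY_N,\cY_{S^3})$. Twisting along an interval of $S^1$ gives a map
\[
\kappa:\Omega^2\cE_1\longrightarrow\Aut(\cY_N)\longrightarrow\cK
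\]
on base components.

\begin{lemma}\label{long}
For $j\geq2$, the kernel of $\kappa_*:\pi_{j+2}\cE_1\to\pi_j\cK$ is a quotient of $\pi_{j+2}SO(3)$.
\end{lemma}
\begin{proof}
This is the delooping of Dwyer and Hess \cite{DH}, which we recall in order to identify the map. The object $\mathsf R$ has a contractible space of automorphisms, so $\Omega\cE_1$ is the space of automorphisms of $\mathsf R$ as an $E_1$-algebra. Twisting along an interval by such an automorphism $\alpha$ replaces the bimodule $\mathsf R$ by the bimodule $\mathsf R_\alpha$. Bimodule structures on the left module $\mathsf R$ correspond to algebra endomorphisms of $\mathsf R$, and the endomorphisms of this left module form the contractible space $E_3(0)$. So $\alpha\mapsto\mathsf R_\alpha$ is an inclusion of components. This identifies $\Omega^2\cE_1$ with the bimodule automorphisms of $\mathsf R$, which form the invertible components of
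\[
T_\infty\Emb^\fr_\partial(D^1\times\R^2,D^1\times\R^2).
\]
The map $\kappa$ forgets the framing and closes up the long knot. Forgetting the framing has fibre $\Omega^2SO(3)$. By isotopy extension for $T_\infty$ \cite[Theorem 6.1]{KnK}, closing up is the inclusion of the fibre of the restriction $\Map(\cY_N,\cY_{S^3})\to\Emb(\R^3,S^3)$ to a ball around the complementary interval. As $\Emb^+(\R^3,S^3)$ is a homotopy torsor under $\Diff^+(S^3)$, the base component of this fibre is $\cK$.
\end{proof}

For a closed connected framed $M$ and $x\in\pi_{i+4}\cE_3$, let $u_x\in\pi_{i+1}\Map(M,\cE_3)$ be the class obtained from the collapse $M\to S^3$ onto a ball.

\begin{proposition}\label{sweep}
Let $M$ be a connected sum of $g\geq0$ copies of $S^1\times S^2$, with any framing, and let $i\ge2$. If $\partial_M(u_x)\in\pi_i\Aut(\cY_M)$ comes from $\pi_i\Diff(M)$, then the restriction of $x$ to $\cE_1$ lies in the kernel of $\kappa_*$.
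\end{proposition}
\begin{proof}
Write $S^3$ as $\overline{\mathbb H}{}^2\times S^1$ with the circles over $\partial\mathbb H^2$ collapsed. The isometries of $\mathbb H^2$ act on it by M\"obius transformations. Choose a Fuchsian Schottky group $\pi$ of rank $g$, with limit set $L$, such that $\Sigma=(\overline{\mathbb H}{}^2\setminus L)/\pi$ is a compact planar surface. Then $M\cong(S^3\setminus L)/\pi$. This is $\Sigma\times S^1$ with the circles over $\partial\Sigma$ collapsed.

Let $V$ range over the poset of open disks and boundary half-disks in $\Sigma$. The preimage $M_V\subset M$ is a solid torus or a ball, and its lifts to $S^3$ are permuted simply transitively by $\pi$. Put
\[
\mathcal S(V)=\big(\Map(\cY_{M_V},\cY_{S^3})_0\big)_{h\Diff^+(S^3)},
\]
where the subscript $0$ denotes the component of these lifts. For a half-disk this is contractible, by the Yoneda lemma. On disks it is the constant functor with value $\cK$, because $\Sigma$ is parallelizable. Hence
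\[
\lim_V\mathcal S(V)\simeq\Map_*(\Sigma/\partial\Sigma,\cK).
\]

Take a point in the universal cover of the identity component of $\Aut(\cY_M)$. Its underlying map $M\to M$ has a preferred $\pi$-equivariant lift. Given a lift of $M_V$, restricting to $M_V$ and applying \eqref{orbit} yields a map $\cY_{M_V}\to\cY_{S^3}$. This is natural in $V$ and $\pi$-equivariant in the choice of the lift. Since $\pi\subset\Diff^+(S^3)$, we obtain a point of $\lim_V\mathcal S(V)$, and thus a homomorphism
\[
\Psi:\pi_i\Aut(\cY_M)\longrightarrow\pi_i\Map_*(\Sigma/\partial\Sigma,\cK).
\]
On diffeomorphisms, the construction factors through the spaces $(\Emb(M_V,S^3)_0)_{h\Diff^+(S^3)}$. These are contractible by isotopy extension and Hatcher's theorem. So $\Psi$ vanishes on the image of $\pi_i\Diff(M)$.

Represent $u_x$ by maps supported in a ball $V_0\times J$, with $V_0$ a disk and $J\subset S^1$ an interval. We may assume that the framing is the product framing there. By the naturality of $\partial$, the class $\Psi(\partial_Mu_x)$ is obtained by twisting each $M_V$ separately. Over $V_0$ this twisting is the restriction to $E_1$ followed by $\kappa$, and elsewhere it is trivial. Therefore $\Psi(\partial_Mu_x)$ is the image of $\pm\kappa_*(x|_{E_1})\in\pi_i\Omega^2\cK$ under the collapse $\Sigma/\partial\Sigma\to S^2$. This collapse has a homotopy section because $\Sigma$ is planar, so it induces an injection on $\pi_i$.
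\end{proof}

\section{The main results}

\begin{proof}[Proof of Theorem \ref{spheres}]
The class $\Phi$ is constructed in Section \ref{sec:alex}. The formula and the statement on the rank are Corollary \ref{rank}. Uncountability follows from Corollary \ref{uncountable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a framing of $M$. The identity components of $T_\infty\Emb(M,M)$ and $\Aut(\cY_M)$ agree.

(1) Twisting by constant maps gives a homomorphism $\pi_3\cE_3\to\pi_2\Aut(\cY^\fr_M)$. Suppose that a family $(a_b)_{b\in S^3}$ lies in its kernel. Then the family of presheaves $\cY^\fr_{M,a_b}$ is trivial. With the notation of Lemma \ref{cover}, we get a family of maps
\[
\cY^\fr_{N,a_b}\longrightarrow\cY^\fr_{M,a_b}\simeq\cY^\fr_M
\]
which equals $e$ at the base point. The underlying maps lift to $M'$, since $S^3$ is simply connected. Using \eqref{orbit} and the embedding $M'\to N$, we obtain a family as in Proposition \ref{torus}. So the class of $(a_b)$ vanishes in $\pi_3\cE_1^{\le k}$ for all $k$. By Corollary \ref{uncountable}, the group $\pi_2\Aut(\cY^\fr_M)$ is uncountable.

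Taking the limit over $U\in\Disk_{/M}$ of the fibre sequences $\Emb^\fr(U,M)\to\Emb(U,M)\to\Map(U,O(3))$, we see that the kernel of $\pi_2\Aut(\cY^\fr_M)\to\pi_2\Aut(\cY_M)$ is a quotient of the countable group $\pi_3\Map(M,O(3))$. Hence $\pi_2\Aut(\cY_M)$ is uncountable. On the other hand $\pi_2\Diff(M)$ is countable, because $\Diff(M)$ is a separable Fr\'echet manifold.

(2) By geometrization, $M$ is a connected sum of spherical space forms and copies of $S^1\times S^2$. It therefore has a finite cover $f:\hat M\to M$, of degree $s$ say, which is a connected sum of $g\geq0$ copies of $S^1\times S^2$. Let $p>s$ be an odd prime for which Proposition \ref{torsion} provides a subgroup $X\cong(\Z/p)^{r+1}$ of $\pi_{2p}\cE_3$. Consider the homomorphism
\[
X\longrightarrow\operatorname{coker}\big(\pi_{2p-4}\Diff(M)\to\pi_{2p-4}\Aut(\cY_M)\big),\qquad x\longmapsto\partial_M(u_x).
\]
Let $x$ lie in its kernel. We have $u_x\circ f=u_{sx}$, so by Lemma \ref{finitecover} the class $\partial_{\hat M}(u_{sx})$ comes from $\Diff(\hat M)$. By Proposition \ref{sweep}, and since $s$ is prime to $p$, the restriction of $x$ lies in $\ker\kappa_*$. By Lemma \ref{long}, the $p$-torsion of $\ker\kappa_*$ has order at most $p$. As $X$ injects into $\pi_{2p}\cE_1$, the kernel of our homomorphism has order at most $p$. Its image therefore contains $(\Z/p)^r$.
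\end{proof}

\section{Applications and further prospects}

\subsection{Cosimplicial models and factorization homology}
For a closed orientable $3$-manifold $M$, Theorem \ref{main} shows that the comparison map from $\Diff(M)$ to the totalization of the cosimplicial model of \cite{HE} is never an equivalence. If $M$ is hyperbolic, the components of $\Diff(M)$ are contractible \cite{Gab}, whereas the totalization has uncountable $\pi_2$.

The factorization homology $\int_MA$ of a disk algebra $A$ is the coend of $A$ with $\cY_M$. So $\Aut(\cY_M)$ acts on it, naturally in $A$. When $A$ is the Yoneda embedding, this is the tautological action on $\cY_M$. Thus factorization homology over any closed orientable $3$-manifold has natural symmetries which do not come from diffeomorphisms.

\subsection{Manifolds with boundary}
The fibre sequence $\Omega^4\cE_3\to T_\infty\Emb_\partial(D^3,D^3)\to\Omega^3O(3)$ of \cite{BW18}, together with Proposition \ref{torsion}, shows that $\pi_{2p-4}T_\infty\Emb_\partial(D^3,D^3)$ contains $(\Z/p)^r$ for all but finitely many $p$.

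We have not treated general manifolds with boundary, nor nonorientable manifolds. In both cases the constant twists of Section \ref{sec:torus} are not directly available: they are not the identity on the boundary, and they require a framing.

\end{document}
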